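\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cT}{\mathcal T}\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Div}{div}

\title[Fluctuations in simply connected domains]{Fluctuations in simply connected domino tilings\\ and space-like maximal surfaces}
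\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider uniformly random domino tilings of simply connected domains with arbitrary boundary heights. Over the liquid region, normalized t-embeddings and origami maps converge along subsequences to space-like maximal surfaces in $\R^{2,2}$ that carry the Kenyon--Okounkov conformal structure. The height fluctuations converge to the Dirichlet Gaussian Free Field in this structure. This extends the picture found by Chelkak and Ramassamy for Aztec diamonds and proves the Kenyon--Okounkov conjecture for uniform domino tilings of simply connected domains.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study uniformly random domino tilings of large simply connected domains. The model example is the Aztec diamond. Its fluctuations converge to the Gaussian Free Field (GFF) in a non-Euclidean conformal structure \cite{CJY,BG}. Chelkak and Ramassamy \cite{CR} identified this structure with that of a space-like maximal surface, which arises as the limit of t-embeddings and their origami maps. We show that both the maximal surface and the GFF appear whatever the shape of the domain.

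We use coordinates $s+it$ in which the Aztec diamond has horizontal and vertical sides. The \emph{cell} $c=s+it\in\mathbb Z[i]$, with $s+t$ even, is the square with \emph{vertices} $c\pm1$, $c\pm i$. It is black if $s,t$ are even and white otherwise. A \emph{domain} is a finite tileable union of cells such that the remaining cells are connected through their sides. Along a side with a white cell on its left, the height function $h$ increases by $\frac34$ if a domino covers the side, and decreases by $\frac14$ otherwise. Put $\bar h=\E h$.

Slopes of height functions fill the square $N=[-\frac14,\frac14]^2$. A slope $p$ inside $N$ determines $z$, $a$, $\lambda$ in the upper half-plane by
\[
a=\frac{z-1}{z+1},\qquad \arg a=2\pi p_s+\frac\pi2,\qquad \arg z=2\pi p_t+\frac\pi2,\qquad \lambda=\frac{z-z^{-1}}2 .
\]
The surface tension $\sigma$ of \cite{CKP,KOS} vanishes on $\partial N$ and satisfies
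\begin{equation}\label{eq:sigma}
\nabla\sigma=\tfrac12(-\log|z|,\log|a|),\qquad
D^2\sigma=\frac{\pi}{\Im\lambda}\begin{pmatrix}|\lambda|^2&-\Re\lambda\\-\Re\lambda&1\end{pmatrix}.
\end{equation}

We say that domains $D_n$ \emph{converge to} $(\Omega,\fh)$ if:
\begin{itemize}
\item the sets $D_n/n$ are uniformly bounded, their complements converge in the Hausdorff metric to that of the open set $\Omega$, and their areas converge to that of $\Omega$;
\item $n^{-1}\bar h_n(n\,\cdot)\to\fh$ locally uniformly in $\Omega$, up to a constant on each component.
\end{itemize}
This covers the setting of the variational principle \cite{CKP}, that is, piecewise smooth Jordan domains with any admissible boundary heights. The \emph{liquid region} $L$ is the set of points where $\nabla\fh$ exists and lies inside $N$. It is open and possibly disconnected. The \emph{Kenyon--Okounkov structure} \cite{KO} on $L$ is the conformal structure for which $ds+\lambda\,dt$ is a $(1,0)$-form. Its Laplacian is $\cL=\Div(D^2\sigma(\nabla\fh)\nabla)$. Let $\cG_L$ be the Dirichlet Green function of $-\cL$; its singularity in a conformal coordinate is $-\frac1{2\pi^2}\log|\zeta-\zeta'|$.

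Recall from \cite{KLRR,CLR1} that a \emph{t-embedding} $\cT$ draws the augmented dual of a dimer graph with convex faces, so that edge lengths are gauge equivalent to the weights and the black angles at each inner vertex add up to $\pi$. The \emph{origami map} $\cO$ folds the plane along the edges. The pair $(\cT,\cO)$ is viewed in $\R^{2,2}=\C^2$ with the form $|\cT|^2-|\cO|^2$. A space-like surface is \emph{maximal} if its coordinates are harmonic in a conformal parameter.

\begin{theorem}\label{thm:surface}
Let $\Gamma_n$ be weighted planar bipartite graphs with outer face of degree $4$. Suppose that, for each compact $S\subset\Omega$ and large $n$, the graph $\Gamma_n$ is the unit-weight grid over $nS$, and that the rescaled mean heights converge to $\fh$. Let $\cT_n$ be t-embeddings of $\Gamma_n$ with convex boundary, and let $L'$ be a component of $L$.

After suitable similarities of $\R^{2,2}$, the maps $(\cT_n,\cO_n)(n\,\cdot)$ are precompact for locally uniform convergence on $L'$. Every limit is an embedding of $L'$ onto a space-like maximal surface and is conformal for the Kenyon--Okounkov structure.
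\end{theorem}

The reduced Aztec diamonds of \cite{CR} are such graphs. For a general domain one can join four boundary cells of alternating colors by new edges, which changes $\bar h$ by $O(1)$. For non-degenerate graphs, t-embeddings then exist by \cite{KLRR}.

\begin{theorem}\label{thm:gff}
Let $D_n$ converge to $(\Omega,\fh)$. For every $f\in C_c(L)$, the variable
\[
X_n(f)=\frac2{n^2}\sum_xf(x/n)\big(h_n(x)-\bar h_n(x)\big)
\]
converges in law to a centered Gaussian variable with variance $\iint f(x)\cG_L(x,y)f(y)\,dx\,dy$.
\end{theorem}

By linearity the convergence is joint in $f$, so the limit is the GFF. Along the way we prove that local statistics converge at every point of $L$ (Proposition~\ref{prop:local}), as conjectured for dominoes in \cite{CKP}.

Maximal surfaces were predicted in general by Chelkak, Laslier and Russkikh \cite{CLR2}, who take them as a hypothesis of their convergence theorem. Berggren, Nicoletti and Russkikh proved the convergence statements left open in \cite{CR} and treated tower graphs, hexagons and some periodic Aztec diamonds \cite{BNR1,BNR2,BNR3}; see also \cite{KV}. These works rely on explicit formulas.

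The GFF limit conjectured in \cite{KO} was known for special boundary conditions, either without frozen regions \cite{Ken01,Ken08,BLR,Las} or with an integrable structure \cite{Pet,CJY,BG,BK,BGG}. The closest result is Huang's recent proof \cite{Hua} for lozenge tilings of polygons with connected liquid region, which constructs an approximate inverse Kasteleyn matrix. For lozenges, local statistics in general domains are due to Aggarwal \cite{Agg}.

Our proof uses no formula for the inverse Kasteleyn matrix of $D_n$. A translate of a solution of the Kasteleyn equation is again a solution, and this forces the limiting surfaces to be maximal. Commuting translations with the Kasteleyn matrix also gives an exact identity for the covariance, in which all boundary terms have one sign. This identity leads to the Dirichlet condition.

\begin{remark}\label{rem:scope}
Theorem~\ref{thm:surface} does not identify the boundary contour of the surface, which \cite{CR} does for Aztec diamonds. Theorem~\ref{thm:gff} makes no statement about fluctuations outside $L$.
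\end{remark}

\begin{remark}
Several tools are borrowed. Proposition~\ref{prop:flat} follows the multiscale strategy of \cite{Agg}, and Lemma~\ref{lem:pde} adapts arguments of \cite{DS}. Loop swapping is from \cite{She}. The bead moves in Lemma~\ref{lem:var} come from \cite{LRS,LT}, and the use of concave weights in Section~\ref{sec:cov} is inspired by \cite{Wil}. The sign property (P3) below underlies \cite{KS,KLRR,Gal}. The coefficients in Lemma~\ref{lem:holder} are a discrete version of Bers' pseudoanalytic functions of the second kind. Harmonic representations of limit shapes related to Proposition~\ref{prop:ward} appear in \cite{KP,ADPZ}.
\end{remark}

\section{Dimers and limit shapes on the square grid}

\subsection{Heights and the Kasteleyn matrix}
We regard a domain as a bipartite graph whose nodes are cells and whose inner faces are its interior vertices. Sections~\ref{sec:local} and~\ref{sec:surface} concern more general weighted planar bipartite graphs. There, every ball is assumed to lie in a part of the graph that is the unit-weight grid.

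On the grid put $K(w,b)=-1$ if $b-w=-1+i$, and $K(w,b)=1$ for the other three neighbors. Let $G=K^{-1}$. Probabilities of edges $(w_j,b_j)$ are given by $\det[G(b_j,w_k)]\prod K(w_j,b_j)$.

For $u$ on black cells and $v$ on white cells, let $\omega(u,v)$ be the $1$-form equal to $v(w)K(w,b)u(b)$ on the side between $w$ and $b$, traversed with $w$ on the left. It is closed where $Ku=0$ and $vK=0$. Write $C(x,y)=\Cov(h(x),h(y))$. We use three classical properties.

\smallskip
(P1) Heights are stochastically monotone in the boundary values and satisfy the FKG inequality \cite{CEP,She}.

\smallskip
(P2) Two independent matchings form loops, and exchanging the matchings along any of these loops preserves their law. This has the following consequences.
\begin{itemize}
\item $C(x,y)\ge0$ is half the expected number of loops around both $x$ and $y$, and the law of $h(y)$ is log-concave.
\item Revealing one edge changes the conditional mean of $h(x)$, or of $h(x)-h(x')$, by at most $1$, since only the loop through that edge contributes. By Azuma's inequality, the height increment along $m$ sides deviates from its mean by more than $r$ with probability at most $2e^{-r^2/2m}$. We call this \emph{concentration}.
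\item If $e=(w,b)$ lies on the outer face, then $\Cov(\mathbf 1_e,h(\cdot))$ has constant sign. Away from $e$ it is a primitive of $-K(w,b)\,\omega(G(\cdot,w),G(b,\cdot))$.
\end{itemize}

(P3) Let $w_1,w_2$ lie on the outer face and put $F=(G(\cdot,w_1),G(\cdot,w_2))$. For a vertex $x$ with black cells $b_1$ and $b_2\in\{b_1+2,b_1+2i\}$, put $\delta(x)=\det(F(b_1),F(b_2))$. Then $|\delta(x)|$ is the partition function with $w_1,w_2,b_1,b_2$ removed, divided by the full one. Moreover, $\delta(x)\delta(x')\ge0$ for adjacent vertices. Both facts are instances of Kasteleyn's sign rule. For the second, remove $w_1,w_2$ and replace the black cell common to $x,x'$ by a new white node joined to their two other black cells.

\subsection{Gibbs states}
For $p$ inside $N$ there is a unique ergodic Gibbs measure $\mu_p$ of slope $p$. It is extremal and has entropy $-\sigma(p)$ per unit area \cite{She,KOS}. Being extremal, it is a limit of uniform measures on domains and obeys concentration.

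Put $u_z(s+it)=a^{s/2}z^{t/2}$ and $v_z(w)=1/u_z(w+1+i)$. After one residue integration, the coupling function of $\mu_p$ from \cite{KOS} reads
\begin{equation}\label{eq:Gp}
G_p(b,w)=\frac1{2\pi i}\int_{\bar z}^z\frac{u_\zeta(b)v_\zeta(w)}{1+\zeta}\,d\zeta
=\Im\frac{u_z(b)v_z(w)\,(1+O(|b-w|^{-1}))}{\pi(1+z)\,\ell(b-w)} .
\end{equation}
The path crosses $\R_+$ if $\Re(b-w)>0$ and $\R_-$ otherwise. Here $\ell=\partial_z\log u_z$ is an $\R$-linear isomorphism of $\C$.

\subsection{Limit shapes}
A \emph{minimizer} is a function with gradient in $N$ that minimizes $\int\sigma(\nabla\fh)$ on subdomains. It is determined by its boundary values \cite[Proposition~4.5]{DS}. By \cite{CKP}, every limit of rescaled mean heights is a minimizer. Put $N_\eta=[-\frac14+\eta,\frac14-\eta]^2$. Throughout, implicit constants and the small exponents $\alpha,\gamma>0$ may depend on $\eta$, and $\gamma$ may decrease from line to line.

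\begin{lemma}\label{lem:pde}
Let $\fh$ be a minimizer in $B(0,1)$.
\begin{enumerate}
\item[(a)] Suppose $\fh$ is within $\eps$ of an affine function of slope $p\in N_\eta$, with $\eps$ small in terms of $\eta$. Then $\fh$ is smooth in $B(0,\frac12)$, where $|\nabla\fh-p|+|D^2\fh|\lesssim\eps$.
\item[(b)] For each $\eps>0$ there is $\theta=\theta(\eps,\eta)$ with this property. If $\nabla\fh\in N_\eta$ along a path from $0$ to $\partial B(0,\frac12)$, then $\nabla\fh$ varies by at most $\eps$ in $B(0,\theta)$.
\end{enumerate}
Moreover, if the complement of $\Omega$ is connected, the components of $L$ are simply connected.
\end{lemma}

\begin{proof}
Approximate $\sigma$ by smooth uniformly convex functions on $\R^2$ that agree with $\sigma$ on compact sets exhausting the interior of $N$ and tend to $+\infty$ outside $N$; compare \cite[Section~5]{DS}. The corresponding minimizers $\fh_m$ are smooth and bounded in $H^1$. They and their first derivatives obey the maximum principle. Hence they are locally equicontinuous, and they converge to $\fh$ by uniqueness.

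Savin's theorem \cite[Theorem~1.1]{Sav} concerns degenerate elliptic equations that are smooth and uniformly elliptic near a given solution. It gives interior $C^{2,\alpha}$ estimates for all uniformly close solutions. This yields (a) for $\fh_m$, uniformly in $m$, and hence for $\fh$. In particular $L$ is open and $\nabla\fh_m\to\nabla\fh$ locally uniformly on $L$.

The equation gives $\det D^2\fh_m\le0$. Two integrations by parts give
$|\int\varphi\det D^2\fh_m|\le\|D^2\varphi\|_\infty\|\nabla\fh_m\|_2^2$ for a cutoff $\varphi$. Thus $|D^2\fh_m|^2$ has bounded integral over the part of $B(0,\frac12)$ where $\nabla\fh_m\in N_{\eta/2}$. So on some circle of radius between $\theta$ and $\sqrt\theta$, the integral of $|D^2\fh_m|$ over this part is $O(|\log\theta|^{-1/2})$. The circle meets the path, so $\nabla\fh_m$ is almost constant on all of it. The maximum principle gives (b).

Finally, on a Jordan curve in $L$ the gradients $\nabla\fh_m$ stay in some $N_\eta$. The same then holds inside the curve, so its interior lies in $L$.
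\end{proof}

On $L$, the Euler--Lagrange equation and the symmetry of $D^2\fh$ say that $\log a\,ds+\log z\,dt$ is closed. Since $d\log z=\lambda\,d\log a$, this is the Burgers equation of \cite{KO}:
\begin{equation}\label{eq:burgers}
dz\wedge(ds+\lambda\,dt)=0 .
\end{equation}

\section{Local statistics}\label{sec:local}

\subsection{Flatness at small scales}
Call $B(y,R)$ \emph{$\eps$-flat with slope $p$} if $|\bar h(x)-\bar h(y)-p\cdot(x-y)|\le\eps R$ on it.

\begin{proposition}\label{prop:flat}
Let $B(y,R)$ be $\eps$-flat with slope $p\in N_\eta$, where $\eps$ is small in terms of $\eta$. Put $\eps_r=\eps(r/R)^\gamma+r^{-\gamma}$. For $R_0(\eta)\le r\le R$, the ball $B(y,r)$ is $O(\eps_r)$-flat with a slope $p_r$. Moreover, $p_R=p$ and $|p_r-p_{r'}|\lesssim\eps_r+\eps_{r'}$.
\end{proposition}

\begin{proof}
Let $Q$ be the square of side $R$ centered at $y$, and normalize $\bar h(y)=0$. We first find a function $g$ with gradient in $N$ and a minimizer $\fh$ on $Q$, with the same boundary values, such that
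\begin{equation}\label{eq:almost}
g-\bar h=O(R^{1-\gamma}),\qquad \int_Q\sigma(\nabla g)\le\int_Q\sigma(\nabla\fh)+O(R^{2-\gamma}).
\end{equation}
We extend heights bilinearly from the vertices of even rows, so that gradients lie in $N$. Put $\kappa=R^{-1/20}$, $l=R^{1/3}$ and $f_0=(1-\kappa)\bar h$. Choose a height function $h_0=f_0+O(1)$. Let $M$ be the set of height functions equal to $h_0$ outside $Q$ and within $2l$ of $\partial Q$. Let $g$ be their mean, averaged over squares of side $l$, and let $\fh$ be the minimizer with the boundary values of $g$. Concentration and (P1) give $g-\bar h=O(\kappa R)$. We bound $|M|$ in two ways.

\emph{Upper bound.} Give a pattern in a box of side $l$ the weight $\exp(B\cdot\int\nabla h)$, where $|B|\lesssim\log l$. There are $e^{O(l)}$ choices of dominoes along the boundary of the box. For each choice, the partition function is, up to a factor $e^{O(l\log l)}$, a minor of the weighted Kasteleyn matrix on a torus of side $l+O(1)$. This minor omits $O(l)$ rows.

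Normalize the largest weight to $1$. The singular values of the torus matrix are values of $|P_B|$, the modulus of the characteristic polynomial. So the minor is at most $l^{O(l)}\prod\max(|P_B|,l^{-1})$. In each angle, $\log\max(|P_B|,l^{-1})$ has variation $O(\log l)$, and the truncation changes the integral by $O(l^{-\gamma})$. The integral of $\log|P_B|$ gives the Legendre transform $\sigma^*(B)$ \cite{KOS}. Hence the total weight is at most $\exp(l^2\sigma^*(B)+O(l^{2-\gamma}))$.

Taking $B=\nabla\sigma((1-l^{-1})p')$, we see that a random pattern with mean slope $p'$ has entropy at most $-l^2\sigma(p')+O(l^{2-\gamma})$. Sum over a partition of $Q$ into boxes, and average over translates of the partition. This gives $\log|M|\le-\int_Q\sigma(\nabla g)+O(R^{2-\gamma})$.

\emph{Lower bound.} The function $(1-\kappa)\fh+\kappa f_0$ has gradient in $(1-\kappa^2)N$. Mollify it at scale $R^{2/3}$ and call the result $f$. On each box of side $R^{1/2}$, it is within $O(R^{1/3})$ of an affine function of some slope $p'$. By concentration and the entropy of $\mu_{p'}$, at least $\exp(-R\sigma(p')-O(R^{1/2}))$ patterns on the box are within $O(R^{1/3})$ of $f$.

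Shrink each box by a large multiple of $R^{1/3}\kappa^{-2}$. Discard the boxes within a large multiple of $R^{2/3}\kappa^{-2}$ of $\partial Q$. Any choice of patterns in the remaining boxes then satisfies, together with the prescribed values $h_0$, the pairwise Lipschitz conditions for heights. So it extends to an element of $M$ \cite{CKP}. Since $\sigma$ is convex and H\"older continuous, $\log|M|\ge-\int_Q\sigma(\nabla\fh)-O(R^{2-\gamma})$. This proves \eqref{eq:almost}.

\emph{Iteration.} By the maximum principle, $\fh$ is within $O(\eps R+R^{1-\gamma})$ of the given plane, so Lemma~\ref{lem:pde}(a) applies. Compare $\fh$ with the competitor $(\fh+g)/2$, using the strong convexity of $\sigma$ near $p$. This gives $\int|\nabla g-\nabla\fh|^2\lesssim R^{2-\gamma}$ on a smaller concentric square. There, $\bar h-\fh$ is therefore within $O(R^{1-\gamma})$ of a constant.

Consequently, for a small fixed $\theta$, the ball $B(y,\theta R)$ is $(\eps/2+O(R^{-\gamma}))$-flat, with slope $p+O(\eps+R^{-\gamma})$. We iterate. The changes of slope are summable, so all slopes stay in $N_{\eta/2}$.
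\end{proof}

Fix $\eps_0=\eps_0(\eta)$ and call a ball \emph{$\eta$-regular} if it is $\eps_0$-flat with slope in $N_\eta$. We take $\eps_0$ so small that Proposition~\ref{prop:flat} applies around every point of the concentric ball of half the radius, even after $\bar h$ is changed by $o(R)$.

Consider regular balls with radii tending to infinity, and points $x$ in their central halves. Along a subsequence, the slopes $p_r$ at $x$ converge for $1\ll r\ll R$ to a \emph{local slope} $p(x)\in N_{\eta/2}$. All $o(1)$ statements below refer to such sequences, and so are uniform.

Concentration gives two more facts. First, $h$ has extremal slope along a horizontal segment of length $m\le R/4$ near $x$ with probability $O(e^{-cm})$. Second, any fixed pattern that extends to a tiling of the plane occurs at $x$ with probability bounded below. Indeed, with probability at least $\frac12$, the heights around a large fixed box are close to a plane of slope in $N_{\eta/2}$. One can then insert the pattern by truncating its extension between the lowest and the highest height functions of the box.

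\subsection{Delocalization}

\begin{lemma}\label{lem:var}
In a large regular ball $B(y,R)$ we have $\Var h(y)\gtrsim\log R$.
\end{lemma}

\begin{proof}
For even $t$, regard the dominoes joining rows $t$ and $t+1$ as beads on a thread, at half-integer values of $s$. The beads determine the tiling. Each bead puts a mark on each of the two neighboring threads, at the abscissa of its cell nearest to that thread. The only constraint is that consecutive beads are separated by exactly one mark from above and one from below. A bead can slide freely between the nearest marks. One step of a slide changes $h$ at one vertex and moves exactly one of the bead's two marks by $2$.

Let $Q_r$ be a square around $y$ of radius about $r$, made of whole threads. Let $\Phi_r$ be the number of slides that lower $h$, minus the number that raise it. We count only slides that change $h$ inside $Q_r$ alone. Reversal of slides gives, for any observable $F$,
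\begin{equation}\label{eq:slides}
\Cov(F,\Phi_r)=\E\sum_{\text{raising slides }h\to h'\text{ in }Q_r}\big(F(h')-F(h)\big).
\end{equation}
In particular $\Cov(h(y),\Phi_r)\gtrsim1$, since $y$ can be raised with probability bounded below.

If the $j$th bead sits at $m_j$ and can slide in $(l_j,r_j)$, then $\Phi_r=\pm\sum(l_j+r_j-2m_j)$. For consecutive beads in $Q_r$, the quantity $r_j+l_{j+1}$ is the sum of the two marks between them. So one step changes $\Phi_r$ by $O(1)$. It does not change $\Phi_r$ at all, unless it occurs next to $\partial Q_r$ or a neighboring thread has no bead between it and $\partial Q_r$.

The number of slides through a vertex is at most the length of a gap between beads, and gaps have exponential tails. Hence \eqref{eq:slides} gives $|\Cov(\Phi_r,\Phi_{r'})|\lesssim re^{-c(r-r')}$ for $r'\le r\le R/8$. The sum $Y=\sum_r\Phi_r/r$ thus satisfies $\Var Y\lesssim\log R$ and $\Cov(h(y),Y)\gtrsim\log R$. Apply the Cauchy--Schwarz inequality.
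\end{proof}

\begin{proposition}\label{prop:local}
In regular balls of growing radii, the law of the tiling near $x$ converges to $\mu_{p(x)}$. Moreover, $G(b,w)-G_{p(x)}(b,w)\to0$ for $b,w$ at bounded distance from $x$.
\end{proposition}

\begin{proof}
Condition on the dominoes that cover the cells outside a square around $x$ of size comparable to $R$. With high probability the remaining domain $D$ still contains a flat ball around $x$, so Lemma~\ref{lem:var} applies. By log-concavity, all atoms of the law of $h(x)$ are then $o(1)$.

For $e\in\{2,2i\}$, superimpose independent tilings of $D$ and $D+e$. They form loops and open paths. The difference of the two height functions is constant on each side of a path. It is $O(1)$ where the path leaves $D\cap(D+e)$. So if an open path meets a fixed neighborhood of $x$, the difference at $x$ is $O(1)$, which has probability $o(1)$. Otherwise, exchanging all loops exchanges the two tilings near $x$.

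Every local limit is therefore a translation-invariant Gibbs measure. By Proposition~\ref{prop:flat} and concentration, almost all of its ergodic components have slope $p(x)$. Hence it equals $\mu_{p(x)}$.

For $G$ we use induction on the graph distance. Take a shortest path $w=w_0,b_0,w_1,\dots,w_k,b_k=b$. The determinant $\det[G(b_j,w_{j'})]$ is, up to sign, the probability of the edges $(w_j,b_j)$. The cofactor of $G(b,w)$ in it is, up to sign, the probability of the edges $(w_{j+1},b_j)$. This is bounded below, because a monotone ribbon extends to a tiling of the plane. All other entries involve closer pairs.
\end{proof}

\section{The limit of t-embeddings and the conformal structure}\label{sec:surface}

\subsection{Local form of Coulomb gauges}
A \emph{boundary source} is a function $G(\cdot,w)$ or $G(b,\cdot)$ with $w$ or $b$ on the outer face. A subgraph of the grid is \emph{simple} if every cell not on the outer face has all four of its edges. Domains are simple, and so are the graphs obtained from them by repeatedly deleting edges or cells on the outer face.

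\begin{lemma}\label{lem:exp}
Consider regular balls of growing radii, and let $z$ correspond to $p(x)$. Let $F$ and $\delta$ be as in {\rm(P3)}.

If $\delta(x)\ne0$, each real combination $u$ of the components of $F$ satisfies
\begin{equation}\label{eq:exp}
u=\Re(\beta u_z)+o(|\beta u_z|)
\end{equation}
on bounded neighborhoods of $x$, where $u\mapsto\beta\in\C$ is a linear isomorphism. If $\delta(x)=0$, the components of $F$ are linearly dependent on such neighborhoods.

In a simple graph, every boundary source satisfies \eqref{eq:exp}, possibly with $\beta=0$. The same statements hold on white cells, with $v_z$ in place of $u_z$.
\end{lemma}

\begin{proof}
Let $b_1,b_2$ be the black cells at $x$. Put $\delta_1(b)=\det(F(b),F(b_2))$ and $\delta_2(b)=\det(F(b_1),F(b))$. For an edge $(w,b)$, the minor of $G$ with rows $b_1,b_2,b$ and columns $w_1,w_2,w$ is a normalized signed count of matchings. Adding the edge $(w,b)$ turns these into matchings counted by $|\delta(x)|$. So the minor is at most $|\delta(x)|$, and
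\[
|\delta_1(b)G(b_1,w)+\delta_2(b)G(b_2,w)|\le2|\delta(x)| .
\]
Use this for two neighbors $w,w+2i$ of $b$, together with Proposition~\ref{prop:local} and \eqref{eq:Gp}. The ratios $u_z(b_1)/u_z(b_2)$ and $v_z(w)/v_z(w+2i)$ are not real. Therefore, for each fixed $b-x$ outside a bounded set and for large $R$,
\begin{equation}\label{eq:growth}
|\delta_1(b)|+|\delta_2(b)|\lesssim|\delta(x)|\,|b-x|\,|u_z(b)/u_z(b_1)| .
\end{equation}
The bound extends to the remaining $b$, because a solution of $Ku=0$ in a disc is determined by its values on a surrounding annulus.

Suppose $\delta(x)\neq0$, and change the basis so that $F(b_1),F(b_2)$ are the coordinate vectors. By \eqref{eq:growth}, a subsequence of $F$ converges to a solution on the whole grid such that $F/|u_z|$ grows at most linearly. The symbol of the equation for $F/|u_z|$ has exactly two zeros on the torus, and both are transversal. By Fourier analysis, each real combination of the limit has the form $\Re((\beta+\beta'\ell)u_z)$.

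We show that $\beta'=0$. Inequality \eqref{eq:growth} holds around every vertex. So $\delta(x')=0$ forces either $F$ to have rank at most one, or $F$ to vanish on both black cells at $x'$. Passing from $x$ to adjacent vertices, we find that $\delta$ never vanishes in the limit. By (P3) it has constant sign.

Thus $\arg F$ increases by an amount in $(0,\pi)$ along each step $2$ or $2i$. These increments add up to zero around each white cell, since their sum is a multiple of $2\pi$ in $(-2\pi,2\pi)$. A generic combination therefore has the same number of sign changes along the two halves of the boundary of a large square. If $\beta'\ne0$, the factor $\beta+\beta'\ell$ winds once around this boundary, and the two numbers differ by $2$. This proves \eqref{eq:exp}.

If $\delta(x)=0$, then $\delta$ vanishes near $x$ by what we have just shown, and \eqref{eq:growth} gives the linear dependence.

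Now let the graph be simple. A nonempty finite set of $m$ white cells has at least $m+2$ neighbors in the grid. By Hall's theorem, the white cells off the outer face can be matched without using $b_1,b_2$. The black cells other than $b_1,b_2$ can be matched too. By the Mendelsohn--Dulmage theorem, one matching covers both sets. It leaves two white cells uncovered, both on the outer face. So boundary sources have rank two on $\{b_1,b_2\}$. Any source that is nonzero near $x$ can thus be paired with another one so that $\delta\ne0$ at a vertex near $x$.
\end{proof}

\subsection{Regularity}
Let $\Lambda u(b)=\frac12(u(b+2i)-u(b-2i))$. This operator preserves solutions of $Ku=0$, and $\Lambda u_z=\lambda u_z$.

Let $u$ satisfy \eqref{eq:exp} with $\beta\neq0$ throughout the central half of a regular ball. For another solution $u'$, define real coefficients $\psi_1(x),\psi_2(x)$ by requiring $u'=\psi_1u+\psi_2\Lambda u$ on the two black cells at $x$. There are two cases of interest.
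\begin{itemize}
\item For $u'=\Lambda^2u$, we have $(\psi_1,\psi_2)=(-|\hat\lambda|^2,2\Re\hat\lambda)$ for some $\hat\lambda(x)=\lambda+o(1)$.
\item If $u,u'$ are combinations as in Lemma~\ref{lem:exp} with $\delta\ne0$, then $\psi=\psi_1+i\psi_2$ stays in a half-plane.
\end{itemize}

\begin{lemma}\label{lem:holder}
In these two cases, the hyperbolic distance between the values of $\hat\lambda$, respectively $\psi$, at points $x,x'\in B(y,R/4)$ is $O((|x-x'|/R)^\alpha)$.
\end{lemma}

\begin{proof}
Write $\psi=(\psi_1,\psi_2)$ in both cases. The four vertices of a black cell are mapped by $\psi$ into a line.

At a white cell $w$, the four vectors $K(w,b)(u,\Lambda u)(b)$ form a convex quadrilateral of bounded shape, by \eqref{eq:exp}. The $\psi$-image of the vertices of $w$ is a quadrilateral with sides orthogonal to these vectors. Its mixed area with the convex one, rotated by $\pi/2$, equals $\frac12Ku'(w)=0$. By Minkowski's inequality, its signed area has the sign opposite to that of the convex one. By compactness, this area is comparable to the squared diameter of the image.

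In the first case put $\Psi=\psi$, which is bounded. In the second, let $\Psi$ be the Cayley transform of $\psi$ that sends $\psi(x)$ to $0$. By Lemma~\ref{lem:exp}, $\psi$ moves by $o(1)$ per step in the hyperbolic metric. So the statements on areas hold for $\Psi$, up to $o(1)$ times the squared diameters.

Let $E(r)$ be the discrete Dirichlet energy of $\Psi$ in the square of radius $r$ around $x$. The signed areas add up to the area enclosed by the image of the boundary. This area is bounded by a constant times the length of that image, and also times the squared length. Hence, with $E'(r)=E(r+4)-E(r-4)$,
\[
E(r)\lesssim\min\big(rE'(r),\sqrt{rE'(r)}\,\big).
\]
The second bound gives $E(R/8)\lesssim1$. The first then gives $E(r)\lesssim(r/R)^{2\alpha}$. Morrey's lemma completes the proof.
\end{proof}

A \emph{boundary kernel} is a non-negative function on vertices that, away from the outer face, is a primitive of a constant multiple of $\omega(u,v)$, where $u$ and $v$ are boundary sources.

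\begin{proposition}\label{prop:kernel}
Let $B(y,R)$ be a large regular ball in a simple graph. Every boundary kernel $P$ has the following properties in $B(y,R/8)$.
\begin{enumerate}
\item[(i)] $P(x)\asymp P(y)$ and $|P(x)-P(x')|\lesssim(|x-x'|/R)^\alpha P(y)$.
\item[(ii)] The mollification $\tilde P$ at a scale of order $R^\gamma$ satisfies $\Div(A\nabla\tilde P)=\Div e$ with $\|e\|_{L^2}\lesssim R^{-\gamma}P(y)$. The matrix $A(x)$ is uniformly elliptic and depends only on the graph.
\item[(iii)] If $R\asymp n$ and the rescaled mean heights converge to $\fh$, every limit of $P(n\,\cdot)/P(y)$ solves $\cL P=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $u$ or $v$ vanishes near one point, it vanishes throughout, and $P$ is constant. Otherwise let $H_0=P$, and let $H_1$ be the primitive obtained by replacing $u$ with $\Lambda u$. Let $m(x)$ be the size of the products $u(b)v(w)$ near $x$.

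Insert \eqref{eq:exp} for $u$ and $v$. The terms containing $u_z\bar v_z$ oscillate and have bounded primitives. The terms containing $u_zv_z$ are translation invariant. So on large fixed scales,
\begin{equation}\label{eq:avg}
dH_0\approx\Re\xi,\qquad dH_1\approx\Re(\lambda\xi),
\end{equation}
where $\xi$ is a multiple of $ds+\lambda\,dt$ of size $m$, proportional to the product of the two amplitudes $\beta$. Hence the linear interpolation of $(H_0,H_1)$ on a fixed coarse grid is quasiregular, with bounded distortion. The Harnack, H\"older and Caccioppoli inequalities \cite{HKM} give (i), and also $\sum m^2\lesssim P(y)^2$.

Define $\hat\lambda(x)$ using any source on black cells that does not vanish near $x$. Either $u$ is proportional to that source, or the second case of Lemma~\ref{lem:holder} applies to the pair. In both cases,
\[
\Lambda^2u=2\Re\hat\lambda\cdot\Lambda u-|\hat\lambda|^2u+O(R^{-\alpha}\max|u|)
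\]
near $x$. In particular, $\hat\lambda$ changes by $O(R^{-\alpha})$ per step, however the sources are chosen.

For white $w$, put $D_sH=H(w+1)-H(w-1)$ and $D_tH=H(w+i)-H(w-i)$. The equations $Ku=0$ at $w$ and $w+2i$ give $D_tH_0=D_sH_1$ exactly. Applying this to $\Lambda u$ as well, we get
\begin{equation}\label{eq:system}
D_sH_1=D_tH_0,\qquad D_tH_1=2\Re\hat\lambda\cdot D_tH_0-|\hat\lambda|^2D_sH_0+O(R^{-\alpha}m).
\end{equation}
Mollify, and equate the mixed derivatives of $\tilde H_1$. This gives (ii), with
\[
A\nabla H=(|\hat\lambda|^2\partial_sH-2\Re\hat\lambda\,\partial_tH,\ \partial_tH).
\]

In the setting of (iii), $\hat\lambda$ converges uniformly to $\lambda(\nabla\fh)$, and \eqref{eq:system} passes to weak limits. Thus \eqref{eq:avg} becomes exact for some $(1,0)$-form $\xi$. Since $dH_0$ and $dH_1$ are closed, \eqref{eq:burgers} gives $\Re d\xi=\Re(\lambda\,d\xi)=0$. So $d\xi=0$. The form $\xi$ is holomorphic and $H_0$ is harmonic.
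\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}
By \cite{KLRR}, we have $d\cT=\omega(u_1+iu_2,v_1+iv_2)$ and $d\cO=\omega(u_1+iu_2,v_1-iv_2)$, up to conjugating $\cO$. Here $u_1,u_2$ span the two boundary sources on black cells, and $v_1,v_2$ span those on white cells. Let $X$ be the $2\times2$ matrix of primitives of $\omega(u_j,v_k)$. Then $|d\cT|^2-|d\cO|^2=-4\det dX$.

The faces of $\cT$ are non-degenerate, so $\delta\ne0$ and Lemma~\ref{lem:exp} applies. Let $\varphi$ be the ratio of the amplitudes $\beta$ of $u_2$ and $u_1$, and let $\varphi'$ be that of $v_2$ and $v_1$. As in \eqref{eq:avg}, on large fixed scales
\begin{equation}\label{eq:weier}
dX\approx\Re\left[\begin{pmatrix}1&\varphi'\\ \varphi&\varphi\varphi'\end{pmatrix}\xi\right],
\qquad\text{and the right side gives}\quad -\det dX=\Im\varphi\,\Im\varphi'\,|\xi|^2 .
\end{equation}
Since $\cO$ is $1$-Lipschitz with respect to $\cT$, we have $\Im\varphi\Im\varphi'>0$. We can therefore change both bases so that $\varphi=\varphi'=i$ at a chosen point of $L'$, and this acts on $X$ by a similarity of $\R^{2,2}$. The inequality between the increments of $\cO$ and $\cT$ is preserved. In particular the new $\cT$ is still injective.

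We have $\varphi=\psi_1+\lambda\psi_2$ up to $o(1)$ in the hyperbolic metric, and likewise for $\varphi'$. By Lemma~\ref{lem:holder}, along a subsequence $\varphi$ and $\varphi'$ converge locally uniformly on $L'$ to functions with values in the upper half-plane. Over compact sets, $\cT$ thus maps cells to convex quadrilaterals of bounded shape. So it is a quasiconformal homeomorphism with bounded distortion.

Fix the images of two points by a translation and a dilation. Then $\cT$ converges along a subsequence to a homeomorphism, and its gradient is locally bounded in $L^2$. The same bound holds for $X$, which also converges along a subsequence.

The last paragraph of the proof of Proposition~\ref{prop:kernel} used only this $L^2$ bound and \eqref{eq:system}. So each entry of the limit is harmonic, and \eqref{eq:weier} holds exactly with a holomorphic form $\xi$. By Lewy's theorem a harmonic homeomorphism has nonzero Jacobian, so $\xi$ does not vanish. The limit is therefore a space-like, conformal and harmonic embedding. \qed

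\section{The limit of the covariance}\label{sec:cov}

\subsection{A summation formula}

\begin{proposition}\label{prop:ward}
For every domain there are boundary kernels $P_j$ and ordinates $t_j$ such that the following holds. Let $\chi$ be a function of $t$, and put $f(t)=-\frac14(\chi(t+2)-2\chi(t)+\chi(t-2))$. At points $y$ of the central half of a large regular ball,
\begin{equation}\label{eq:ward}
2\sum_xf(t_x)C(x,y)=\sum_j\big(\chi(t_y)-\chi(t_j)\big)P_j(y)+O(\|\nabla\chi\|_\infty),
\end{equation}
and $\nu_t(y):=\sum_jP_j(y)=\pi^{-1}\Im\lambda+o(1)$.

The same holds with $s$ in place of $t$, with $\nu_s=\pi^{-1}|\lambda|^{-2}\Im\lambda+o(1)$. Moreover,
\begin{equation}\label{eq:flux}
\sum_{x\text{ adjacent to a boundary vertex}}C(x,y)\le4\big(\nu_s(y)+\nu_t(y)\big).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $D$ is connected through sides. Its boundary is then a simple closed curve.

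Draw a vertical ray downwards from $y+\frac12$. For a matrix $Y(w,b)$, let $Y^\#$ be obtained by multiplying each entry by the signed number of crossings of the segment $[w,b]$ with the ray. The sign is $+$ if $w$ is on the left. Up to a constant, $h(y)$ is the signed number of dimers crossing the ray. So the first-order change of $\bar h(y)$ under $K\to K+\eps Y$ is
\[
\cR(Y)=\Tr(Y^\#G)-\Tr(K^\#GYG).
\]
Define operators on the cells of $D$ by $\mathcal Au(b)=\chi(t_b)u(b+2i)$ and $\mathcal A'v(w)=\chi(t_w+1)v(w+2i)$, with functions extended by zero. We compute $\cR(Y)$ in two ways for $Y=K\mathcal A-\mathcal A'K$.

\emph{First computation.} Since $GYG=\mathcal AG-G\mathcal A'$,
\[
\cR(Y)=\Tr\big(((K\mathcal A)^\#-K^\#\mathcal A)G\big)-\Tr\big(((\mathcal A'K)^\#-\mathcal A'K^\#)G\big).
\]
The ray commutes with vertical shifts except at its tip, so only two entries survive. For even $t_y$ and $w=y-i$, they give
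\[
\cR(Y)=-\chi(t_y)\big(G(w+1+3i,w)+G(w+1+i,w)\big).
\]
By Proposition~\ref{prop:local} and \eqref{eq:Gp}, the bracket tends to $\frac1{2\pi i}\int_{\bar z}^zd\zeta=\Im z/\pi$. For odd $t_y$, the two entries are of the form $G(w-1+3i,w)$ and $-G(w'-1+i,w')$, with the same total limit. Their coefficients are $-\chi(t_y\pm1)$.

\emph{Second computation.} For $w,b\in D$, using the signs $K$ of the whole grid,
\[
Y(w,b)=K(w,b-2i)\big[\chi(t_b-2)\mathbf 1_{b-2i\in D}-\chi(t_w+1)\mathbf 1_{w+2i\in D}\big].
\]
There are two kinds of entries.

Let $b=w\pm1+i$. Then $K(w,b-2i)=1$, and a unit entry at $(w,b)$ contributes $C(w+i,y)-C(w\pm1,y)$ to $\cR$. If we replace both indicators by $1$, these entries give
\begin{equation}\label{eq:bulk}
\sum_{w\in D}\big(\chi(t_w-1)-\chi(t_w+1)\big)\big(2C(w+i,y)-C(w+1,y)-C(w-1,y)\big).
\end{equation}
If $b-2i\notin D$, then $w\pm1$ is a boundary vertex, and the correction is $-\chi(t_w-1)C(w+i,y)$. If $w+2i\notin D$, then $w+i$ is a boundary vertex, and the correction is $-\chi(t_w+1)C(w\pm1,y)$. By (P2), these covariances are boundary kernels.

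Let $b=w\pm1+3i$. The entry vanishes unless exactly one of $b-2i$ and $w+2i$ is missing from $D$. Since $\partial D$ is simple, in that case $D$ contains the path $w$, $w\mp1+i$, $w+2i$, $b$ or the path $w$, $b-2i$, $w\pm2+2i$, $b$, respectively. Draw a new edge from $w$ to $b$ in the outer face.

In all four cases the new edge, with sign $+1$, closes a quadrilateral face that obeys the Kasteleyn condition. The entry of $Y$ is $-\chi(t_w+1)$ if this face lies to the left of the new edge, and $+\chi(t_w+1)$ if it lies to the right. A matching that uses the new edge raises this face in the first case and lowers it in the second. By the loop argument of (P2), the mean height at $y$ moves in the same direction. So each such entry contributes $-\chi(t_w+1)$ times a non-negative function of $y$. This function is a primitive of $\pm\omega(G(\cdot,w),G(b,\cdot))$, hence a boundary kernel.

\emph{Symmetrization.} Add the same identity for the domain reflected in the horizontal axis. This reflection replaces $z$ by $1/\bar z$. The two sums \eqref{eq:bulk} add up to $-8\sum_{t_x\text{ even}}f(t_x)C(x,y)$, and the limits at the tip add up to $\frac2\pi\Im\lambda$. Translation by $1+i$, which exchanges the colors, gives the corresponding identity for odd $t_x$. Add the two and divide by $4$. The case $\chi=1$ identifies the tip terms with $\sum_jP_j$, and \eqref{eq:ward} follows. Exchanging the axes gives the formula for $s$.

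Finally, let $x$ be an interior vertex adjacent to a boundary vertex $x'$. A missing cell at $x'$ is a translate, by $\pm2$ or $\pm2i$, of one of the two cells along the side $xx'$. For that shift, $C(x,\cdot)$ is one of the corrections to \eqref{eq:bulk}. This gives \eqref{eq:flux}.
\end{proof}

\subsection{The equation in the liquid region}
From now on $D_n$ converges to $(\Omega,\fh)$, and we pass to subsequences freely. For an axis-parallel rectangle $Q$ put
\[
U_{n,Q}(y)=\frac2{n^2}\sum_{x\in nQ}C(x,y),\qquad U_n(y)=\frac2{n^2}\sum_xC(x,y).
\]
Apply \eqref{eq:ward} with $\chi(t)=\chi_0(t/n)$, where $\chi_0''=-1$ and $\chi_0\ge0$ on the range of $D_n/n$. Do the same in the other direction. In large regular balls we obtain
\begin{equation}\label{eq:barrier}
U_n\le\mathrm{const}\cdot\min\big(\Im\lambda,\ |\lambda|^{-2}\Im\lambda\big)+o(1),
\end{equation}
with a constant independent of $\eta$. The minimum is at most $1$, and it tends to $0$ as the slope approaches $\partial N$. Let $U$ and $U_Q$ be the limits on $L$. The first is locally uniform, by \eqref{eq:ward} and Proposition~\ref{prop:kernel}(i). The second is weak.

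\begin{lemma}\label{lem:eq}
On $L$ we have $-\cL U=1$ and $-\cL U_Q=\mathbf 1_Q$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:kernel}(iii), the limits of $\sum_j\chi(t_j)P_j$ are harmonic. Taking $\chi$ constant and then linear in \eqref{eq:ward}, we see that $\nu=\pi^{-1}\Im\lambda$ and $t\nu$ are harmonic. By \eqref{eq:sigma}, it follows that $\cL(\chi_0(t)\nu)=\chi_0''$. This proves the lemma for $U$ and for horizontal strips $Q$. Vertical strips are symmetric.

Next we show that $U_Q$ is harmonic near any $y\in L\setminus\overline Q$. Choose an axis-parallel line separating $y$ from $Q$. Reveal the edges on the side of $Q$ one at a time, always choosing an edge on the outer face of the remaining graph. That graph stays simple. By (P2), the martingale decomposition of the covariance writes $U_{n,Q}$ as the expectation of a sum of $O(n^2)$ bounded boundary kernels of these graphs.

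By concentration, outside an event of probability $e^{-n^c}$, all conditional mean heights near $ny$ are within $o(n)$ of $\bar h_n$. So Proposition~\ref{prop:kernel}(iii) applies to all these kernels uniformly. Their sum is controlled by $U_n$, and $U_Q$ is harmonic near $y$.

Near any point other than a corner of $Q$, the function $U_Q$ is thus harmonic, or differs by a harmonic function from the one associated with a strip. The four corners are removable because $U_Q$ is bounded.
\end{proof}

\subsection{The boundary layer}
Let $d(y)$ be the distance from $y$ to the complement of $D_n$. For $e\in\{\pm2,\pm2i\}$, put $q_e(x)=\P(h(x+e)-h(x)=\frac12)$. Let $\varpi(x,y)$ be the probability that some loop of two independent tilings surrounds both $x$ and $y$.

\begin{lemma}\label{lem:fkg}
If $d(x),d(y)>5$, then $q_e(x)\ge\frac12q_e(y)\varpi(x,y)$.
\end{lemma}

\begin{proof}
Let $h,h'$ be independent and put $g=h'(\cdot+e)+\frac12-h$. This is an integer-valued function on the vertices of the cells of $D\cap(D-e)$. Paths below run along sides of these cells. Let $\partial$ be the set of such vertices $x'$ for which $x'$ or $x'+e$ is on $\partial D$. On $\partial$ we have $g\in\{0,1\}$.

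Let $\hat g(x)\in\{0,1\}$ be the value of $g$ just outside the outermost closed level loop around $x$, or $g(x)$ if there is none. Exchanging loops gives $q_e(x)=\E g(x)=\P(\hat g(x)=1)$. Let $O$ be the set of vertices joined to $\partial$ within $\{g\ge1\}$. Then $\hat g(x)=1$ exactly when every path from $x$ to $\partial$ meets $O$. This event is increasing in $(h',-h)$.

Let $I$ be the increasing event that some connected set $S\subset\{g\ge1\}$ meets every path from $x$ or $y$ to $\partial$. We have $g\ge h'-h$. So $I$ holds if $h'-h=1$ just inside the outermost loop of $(h,h')$ around both points: take for $S$ the vertices lining this loop from inside. Thus $\P(I)\ge\frac12\varpi(x,y)$.

On $I$, the equality $\hat g(y)=1$ implies $\hat g(x)=1$. Indeed, a path from $x$ to $\partial$ avoiding $O$ meets $S$, so $S$ is disjoint from $O$. One can then go from $y$ to $S$, along $S$, and on to $\partial$ without meeting $O$. The FKG inequality completes the proof.
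\end{proof}

\begin{lemma}\label{lem:count}
Fix $k$, $\eps$ and $\eta$. Consider the vertices $y$ with $d(y)\le k$ and $U_n(y)>\eps$ that are centers of $\eta$-regular balls of radius at least a large constant $R_0(\eta)$. Their number stays bounded as $n\to\infty$.
\end{lemma}

\begin{proof}
At most $O(k)$ loops surround such a vertex $y$, and all $q_e(y)$ are bounded below. By Lemma~\ref{lem:fkg}, $C(x,y)\lesssim k\min_eq_e(x)$.

The non-negative functions $q_e(n\,\cdot)$ converge weakly to $\frac12+e\cdot\nabla\fh$. Almost everywhere in $\Omega\setminus L$, one of these limits is zero. Since the areas converge, there is a finite union of squares $S\subset L$ such that all the vertices under consideration satisfy
\[
\phi(y):=\Cov(F,h(y))>\eps/2,\qquad F=\frac2{n^2}\sum_{x\in nS}h(x).
\]

The \emph{depth} of a vertex is its distance, along sides, from the vertices of cells outside $D_n$. We prove by induction on $j$ that, for every $\tau>0$, only boundedly many vertices of depth at most $j$ have $\phi\ge\tau$. For $j=0$ there are none.

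Let $y$ have depth $j$. Translate an outside cell along a shortest path towards $y$, stopping one step before $y$. This gives a chain of cells attached to the outside. All its vertices have depth less than $j$, and one of them is adjacent to $y$.

Suppose the claim fails for $j$ and $\tau$. Fix a large $m$, and then a small $\tau'$. By the induction hypothesis, for infinitely many $n$ there are $y_1,\dots,y_m$ of depth $j$ with $\phi\ge\tau$ whose chains contain only vertices with $\phi<\tau'$. Let $\mathcal F$ be generated by the dominoes covering these chains. Equivalently, it is generated by the heights at a set $W$ of at most $4jm$ vertices.

For any $\mathcal F$-measurable $Y$ with $|Y|\le1$, both functions $2\sum_Wh\pm Y$ are increasing. By FKG, $|\Cov(F,Y)|\le8jm\tau'$. Each $h(y_l)$ fluctuates by at most $j$, so for small $\tau'$
\[
\E\Cov(F,h(y_l)\mid\mathcal F)\ge\tau-8j^2m\tau'\ge\tau/2 .
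\]
Given $\mathcal F$, the rest is a domain, in which each $y_l$ is either determined or adjacent to a boundary vertex. By (P2) its mean height differs from $\bar h_n$ by $O(jm)$, so the balls around $nS$ stay regular. For large $n$, \eqref{eq:flux} then bounds $\sum_l\Cov(F,h(y_l)\mid\mathcal F)$ by a constant independent of $m$. This is a contradiction for large $m$.
\end{proof}

\subsection{The Dirichlet condition}

\begin{proposition}\label{prop:cov}
If $f$ is bounded, Riemann integrable and compactly supported in $L$, then $\Var X_n(f)\to\iint f(x)\cG_L(x,y)f(y)\,dx\,dy$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:eq}, the functions $U_Q-\cG_L\mathbf 1_Q$ and $(U-U_Q)-\cG_L\mathbf 1_{L\setminus Q}$ are non-negative and harmonic. It suffices to show that their sum $w=U-\cG_L1$ vanishes. For then $U_Q=\cG_L\mathbf 1_Q$ for all $Q$. Since $C\ge0$ and $U$ is bounded, we can approximate $f$ by step functions.

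Suppose $w(y_0)>3\eps$, and let $Z$ be the component of $\{w>3\eps\}$ containing $y_0$. Choose $\eta$ so that the right side of \eqref{eq:barrier} is less than $\eps$ for slopes outside $N_{2\eta}$. Then $\nabla\fh\in N_{2\eta}$ on $Z$, and Lemma~\ref{lem:pde}(b) gives $\overline Z\cap\Omega\subset L$.

We shall prove that $\overline Z\cap\partial\Omega$ is finite. This suffices. Indeed, $(w-3\eps)\mathbf 1_Z$ is then a bounded, compactly supported subsolution of a uniformly elliptic equation in the plane minus a finite set. Points have zero capacity, so it vanishes, which is absurd.

We will choose a small $\theta$, a large $\rho$ and a large $k$, in this order. Let $\cZ_n$ be the lattice cluster of $ny_0$ in the set of vertices $x$ such that $d(x)\ge k/\rho$ and $B(x,\theta d(x))$ is $\eta$-regular. For small $\theta$, Lemma~\ref{lem:pde}(b) shows that $\cZ_n$ contains any given compact part of $nZ$ once $n$ is large. In particular, its diameter is at least $c_0n$, with $c_0$ independent of $\theta$.

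\smallskip\emph{Step 1: propagation.} We claim that if $x\in\cZ_n$, $U_n(x)\ge\eps$ and $d(x)$ is large, then $B(x',\theta d(x'))$ is regular for all $x'\in B(x,\theta d(x))$.

Suppose not, and rescale by $d(x)\to\infty$. The mean heights converge to a minimizer, whose slope at the origin lies in $N_{2\eta}$ by \eqref{eq:barrier}. The cluster $\cZ_n$ provides a path from the origin to a definite distance, independent of $\theta$, along which the slope lies in $N_{\eta/2}$. For small $\theta$, Lemma~\ref{lem:pde}(b) shows that the gradient varies by less than $\eps_0/2$ on $B(0,3\theta)$. This is a contradiction.

\smallskip\emph{Step 2: one scale.} Let $y\in\cZ_n$ and $d=d(y)>k$. Put
\[
M_1=\max_{\cZ_n\cap B(y,4d)}U_n,\qquad
M_0=\max\big(\eps,\ \max\{U_n(x):x\in\cZ_n\cap B(y,4d),\ d(x)\le2d/\rho\}\big).
\]
We claim that, with $c=c(\eta)>0$ independent of $\rho$,
\begin{equation}\label{eq:step}
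U_n(y)\le(1-c)M_1+cM_0+C_\rho\big(d^{-\gamma}+d/n\big).
\end{equation}
This is clear if $U_n(y)\le M_0$. Otherwise let $V$ be the cluster of $y$ in $\cZ_n\cap B(y,4d)\cap\{U_n>M_0\}$. By Step 1, a neighborhood $V'$ of $V$, of width comparable to $\theta d/\rho$, is covered by the central parts of regular balls. Also, $U_n\le M_0$ on the outer boundary of $V$ inside $B(y,4d)$.

By \eqref{eq:ward}, on $V'$ we have $U_n=W+O(d/n)$, where $W=\sum_j(\chi(t_y)-\chi(t_j))P_j$. The sum $\sum_jP_j$ is bounded there. By Proposition~\ref{prop:kernel}, the mollification $\tilde W=W+O(d^{-\gamma})$ satisfies $\Div(A\nabla\tilde W)=\Div e$ in $V'$, with $\|e\|_2\lesssim d^{-\gamma}$.

Extend $A$ by the identity and $e$ by zero. Solve $\Div(A\nabla W_0)=\Div e$ in $B(y,5d)$ with zero boundary values. Then $\|\nabla W_0\|_2\lesssim d^{-\gamma}$. Near $V$, both $\tilde W$ and the solution $\tilde W-W_0$ are H\"older continuous at scale $d$. Hence $W_0=O(d^{-\gamma})$ there, after decreasing $\gamma$.

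Subtract $M_0+C_\rho(d^{-\gamma}+d/n)$ from $\tilde W-W_0$, take the positive part on $V$, and extend it by zero. The result is a subsolution in $B(y,4d)$. It vanishes near the complement of $D_n$, which contains a continuum joining $\partial B(y,d)$ to $\partial B(y,4d)$. Such a continuum has capacity bounded below. The standard capacitary estimate \cite[Chapter~6]{HKM} bounds the subsolution at $y$ by $1-c$ times its supremum. This gives \eqref{eq:step}.

\smallskip\emph{Step 3: all scales.} Choose $\alpha\le\gamma$ small and then $\rho$ large, so that
\begin{equation}\label{eq:choice}
(1-c)5^\alpha+c(2/\rho)^\alpha\le1-c/4,\qquad c(\rho/2)^\alpha\ge2 .
\end{equation}
Choose $k$ so large that Steps 1 and 2 apply and $\eps(k/\rho)^\alpha>C_\rho$. By Lemma~\ref{lem:count}, the vertices of $\cZ_n$ with $d\le k$ and $U_n>\eps$ converge, after rescaling, to a finite set $E$.

Let $y_*\in\partial\Omega\setminus E$, and let $2r$ be smaller than its distance to $E$. On $\cZ_n\cap B(ny_*,rn)$, compare $U_n$ with
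\[
\Psi(y)=2\eps-\eps\Big(\frac k{\rho\,d(y)}\Big)^\alpha+A_1\Big(\frac{d(y)}n\Big)^\alpha+A_2\Big|\frac yn-y_*\Big|\ \ge\ \eps .
\]
Suppose $U_n-\Psi$ has a positive maximum, at $y$. Then $U_n(y)>\eps$, so $d=d(y)>k$. Since $U_n$ is bounded on $\cZ_n$, a large $A_2$ ensures that $B(y,4d)\subset B(ny_*,rn)$. Bound $M_0$ and $M_1$ by means of $\Psi$, and use \eqref{eq:step} and \eqref{eq:choice}. We get
\[
0\le-\eps(k/\rho)^\alpha d^{-\alpha}-\tfrac c4A_1(d/n)^\alpha+C_\rho d^{-\gamma}+(C_\rho+4A_2)\,d/n .
\]
This is false for large $A_1$. Hence $U_n\le\Psi$. In the limit, $U<3\eps$ on $Z$ near $y_*$. As $U\ge w>3\eps$ on $Z$, we conclude that $y_*\notin\overline Z$. Thus $\overline Z\cap\partial\Omega\subset E$.
\end{proof}

\section{The Gaussian limit}

Proposition~\ref{prop:cov} applies to the domains that remain during an exploration of the tiling. We use this to prove Theorem~\ref{thm:gff} by a martingale argument. For open $L'\subset L$, write $\cG_{L'}[f]=\iint f\cG_{L'}f$.

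\subsection{The exploration}
The components of $L$ are simply connected. So there is a finite union of grid squares $S\subset L$, with connected complement, whose interior $L_0$ contains the support of $f$ and makes $\cG_{L_0}[f]$ as close to $\cG_L[f]$ as we wish.

Divide $S$ into closed squares $Q_1,\dots,Q_J$ of side $\tau$, in lexicographic order, and put $L_j=L_0\setminus(Q_1\cup\dots\cup Q_j)$. First reveal the dominoes covering cells outside $nS$. Then reveal those covering $nQ_1,nQ_2,\dots$, one cell at a time and in lexicographic order.

At every moment the unexplored part is a domain. By concentration, outside an event of probability $e^{-n^c}$, all conditional mean heights on $nS$ are within $o(n)$ of $\bar h_n$. All variances are at most polynomial in $n$, so we may discard this event. By passing to subsequences, Proposition~\ref{prop:cov} then applies to the unexplored domains, uniformly in time.

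The first stage contributes the variance $\cG_L[f]-\cG_{L_0}[f]+o(1)$, which is small. Let $\Delta_j(f)$ be the increment of the conditional mean of $X_n(f)$ while $Q_j$ is explored, and put $\mathcal E_j=\cG_{L_{j-1}}-\cG_{L_j}$. For bounded piecewise continuous $\varphi$ with compact support in $L$,
\begin{equation}\label{eq:incr}
\E\Delta_j(\varphi)^2\to\mathcal E_j[\varphi].
\end{equation}
To see this, apply Proposition~\ref{prop:cov} to the part of $\varphi$ away from $\partial L_j$. The part in a thin neighborhood of $\partial L_j$ has small expected conditional variance, because its unconditional variance is small.

\subsection{Proof of Theorem~\ref{thm:gff}}
We replace $f$, separately for each square, by a function of small mass. Let $\mu_j$ be the balayage of $f\mathbf 1_{L_j}$ onto $Q_j$ in $L_{j-1}$. The potential of $f\mathbf 1_{L_j}-\mu_j$ vanishes on $Q_j$, so $\mathcal E_j[f\mathbf 1_{L_j}-\mu_j]=0$.

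The operator $\cL$ is uniformly elliptic near $S$, and points are polar. Hence the total variation of $\mu_j$ tends to zero with $\tau$, uniformly in $j$. So does $\mathcal E_j[\mu_j]$, which is at most this total variation times $\sup\cG_L|f|$. Also,
\[
\sum_j\mathcal E_j[f\mathbf 1_{Q_j}]\lesssim\tau^2\log(1/\tau).
\]
Restrict $\mu_j$ to a compact subset of $L_{j-1}$, push it slightly off $Q_j$, and mollify it. We obtain $f_j\in C_c(L_j)$ and $\kappa=\kappa(\tau)\to0$ such that
\[
\|f_j\|_{L^1}\le\kappa,\qquad v_j:=\mathcal E_j[f_j]\le\kappa,\qquad \sum_j\mathcal E_j[f-f_j]\le\kappa .
\]
By \eqref{eq:incr}, replacing $\sum_j\Delta_j(f)$ with $\sum_j\Delta_j(f_j)$ costs $O(\sqrt\kappa)+o(1)$ in $L^2$. Moreover, $\sum_jv_j=\cG_{L_0}[f]+O(\sqrt\kappa)$.

While $Q_j$ is explored, the unexplored region lies between $L_j$ and $L_{j-1}$. By Proposition~\ref{prop:cov}, the conditional variance of what remains of $\Delta_j(f_j)$ is at most $v_j+o(1)$ at all times. At the start it equals $v_j+o(1)$. By (P2), revealing one domino moves this martingale by $O(\kappa)$. The Burkholder--Rosenthal inequality gives
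\[
\E\Delta_j(f_j)^4\lesssim v_j^2+\kappa^2v_j+o(1),\qquad\text{hence}\qquad
\sum_j\E|\Delta_j(f_j)|^3\lesssim\sqrt\kappa+o(1).
\]
Expand the conditional characteristic functions of the $J$ increments, one after another. For fixed real $r$ this yields
\[
\E\exp\Big(ir\sum_j\Delta_j(f_j)\Big)=\exp\big(-\tfrac12r^2\cG_{L_0}[f]\big)+O(\sqrt\kappa)+o(1).
\]
Let $n\to\infty$, then $\tau\to0$, and finally let $S$ exhaust $L$. \qed

\section{Conclusion}

The description of Aztec diamond fluctuations in \cite{CR} is a general feature of the uniform square grid. Translation invariance of the weights makes the limits of t-embeddings maximal and fixes their conformal structure. The same invariance, through Proposition~\ref{prop:ward}, gives the Dirichlet condition at both frozen and rough boundaries.

The argument uses simple connectivity and uniform weights in an essential way. Holes and gaseous regions are expected to add a discrete Gaussian component, and they are not covered here. It also remains to determine the boundary contour of the limiting surface for a general domain, and to treat perfect t-embeddings whose outer face has unbounded degree.

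\end{document}
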